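\documentclass{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\K}{\mathcal K}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dist}{\operatorname{dist}}

\title[Vortex Gibbs states]{Vortex Gibbs states for XY spin systems and screw dislocations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the $XY$ spin system and the discrete screw dislocation model on $\Z^d$ at positive temperature. We prove that, for $d\ge4$ and low temperature, both models have Gibbs states in which a flat vortex sheet of codimension two stays pinned to the lattice. This answers a question raised by Fr\"ohlich and Pfister in 1983. For the $XY$ model in dimension $d\ge5$ we prove that Gibbs states which break translation invariance exist at every temperature below the critical one. The proofs combine a topological constraint with reflection positivity in the directions parallel to the sheet. The low temperature result also uses the instability of a planar vortex centered on a bond.
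\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}

Vortices in planar magnets and screw dislocations in crystals are singularities of the same kind: a phase fails to be single valued around a set of codimension two. Their role in thermodynamics was recognized by Berezinskii \cite{B} and by Kosterlitz and Thouless \cite{KT}. Mathematically they have been studied along two rather separate lines.

The first line is variational and concerns zero temperature. The singularities of the $XY$ spin system and of the screw dislocation ($SD$) model were analyzed by $\Gamma$-convergence in \cite{AC} and \cite{Po}. Alicandro, Cicalese and Ponsiglione \cite{ACP} then showed that, in the plane and in all logarithmic energy regimes, both models are variationally equivalent to the Ginzburg-Landau functional. Later work has dealt with the next order term and with the pinning of singularities by the lattice \cite{ADGP,HO}, and with dislocation lines in three dimensions \cite{CGO}. In all these results a singularity has a definite position.

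The second line concerns positive temperature. It includes long range order for $d\ge3$ \cite{FSS,GS}, the Kosterlitz-Thouless phase for $d=2$ \cite{FS}, and very recent preprints on the fine structure of that phase \cite{OAI,PW}. These results describe homogeneous phases, in which vortices are thermal excitations.

In this paper we ask whether the singularities of the first theory exist in the second. Is there an infinite volume Gibbs state, at a fixed positive temperature, which contains a vortex at a definite position? For the interfaces of the Ising model the corresponding question was answered by Dobrushin \cite{D}, and by van Beijeren \cite{vB} with a different method. For the $XY$ model it was examined by Fr\"ohlich and Pfister \cite{FP}. They showed that this model has no interfaces and that, apart from countably many temperatures at most, its periodic Gibbs states are translation invariant. They also raised the possibility that, for $d\ge4$, translation invariance is broken by a vortex sheet forced through the system. To our knowledge this has remained open, and no Gibbs state of the nearest neighbor $XY$ model without translation invariance was known in any dimension.

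The restriction on $d$ is natural. The singular set has dimension $d-2$, and thermal fluctuations are expected to delocalize a point or a line. A surface can be held in place by the lattice, and an object of dimension three or more should be rigid by itself. The usual methods are hard to apply, however. The energy of a vortex sheet per unit area diverges logarithmically, the surrounding medium is massless, and there is no order structure like the one available for interfaces.

We prove two results. In Theorem \ref{thmA} we show that, for every $d\ge4$ and every large inverse temperature $\beta$, the $XY$ and $SD$ models have a Gibbs state $\mu$ whose vorticity $q$ satisfies
\[
\mu\big(q(0,y)=1\big)\ge1-e^{-c\beta}\qquad\text{for every }y\in\Z^{d-2}.
\]
This state is not periodic. In Theorem \ref{thmB} we show that, for the $XY$ model with $d\ge5$, a defect survives in the whole ordered phase. For every $\beta>\beta_c$ there is a Gibbs state whose magnetization depends on two coordinates only, vanishes or turns by at least $\pi$ around one plaquette, and approaches its bulk modulus outside a set of density zero. This range of $\beta$ is optimal, up to the endpoint.

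The proofs avoid any estimate of the free energy of the sheet. We work on a torus threaded by one quantum of magnetic flux. This forces a net vorticity equal to one in every transverse section, while the field disappears in the limit. We let the system choose the position of the vortex, and recenter afterwards. The torus is reflection positive in the $d-2$ directions parallel to the sheet, and the resulting bounds do not depend on its transverse size. At low temperature they imply that the sheet can move only through rare defects, because a planar ground state cannot have a vortex centered on a bond. For $d\ge5$ they give an infrared bound in each plane parallel to the sheet, at every temperature.

Several ingredients are classical. The domination inequality and the infrared bound are those of \cite{FSS,FILS}. Reflections parallel to a defect were used for interfaces by Shlosman and Vignaud \cite{SV}, and the combination of Peierls estimates with a forbidden range of a local observable goes back to \cite{KS}. Our comparison of Gibbs states with equal energy follows \cite{G,L,MMP,FP}. The lattice barrier for an $XY$ vortex was computed numerically in \cite{LAT}.

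As a byproduct, the method gives Gibbs states without translation invariance for the $O(n)$ models in dimension $d\ge n+3$ (Theorem \ref{thmC}). We do not treat $d\le3$, and we do not prove that our states contain only one sheet.

The paper is organized as follows. Sections \ref{models} and \ref{sing} introduce the models and their singularities. Section \ref{refl} contains the reflection argument. The two main theorems are proved in Sections \ref{low} and \ref{all}. Section \ref{further} discusses other symmetry groups and open problems.

\section{Overview of the models}\label{models}

\subsection{The discrete lattice}
We set $k:=d-2$ and write the points of $\Z^d$ as $z=(x,y)\in\Z^2\times\Z^k$. A bond is a pair $b=(z,z+e_j)$. It is \emph{transverse} if $j\le2$ and \emph{longitudinal} if $j\ge3$. The same words are used for translations. A configuration is a map $\theta:\Z^d\to\R/2\pi\Z$. We set $v:=e^{i\theta}$ and $\nabla_b\theta:=\theta_{z+e_j}-\theta_z$.

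The letters $c,C$ denote positive constants which may change from line to line. They depend only on $d$ unless otherwise stated.

\subsection{XY spin systems and screw dislocations}
The energies considered in \cite{ACP} have the form $\sum_bf(\nabla_b\theta)$, with
\[
f(t)=1-\cos t\quad(XY),\qquad f(t)=\tfrac12\dist^2(t,2\pi\Z)\quad(SD).
\]
In the second case $\theta/2\pi$ is the displacement, and the energy is normalized by a factor $4\pi^2$. This $f$ arises by minimizing over an integer plastic strain on each bond. At positive temperature the plastic strain is summed over instead, which gives the Villain model. The bond weights are therefore
\[
w_\beta(t)=e^{-\beta(1-\cos t)}\quad(XY),\qquad w_\beta(t)=\sum_{n\in\Z}e^{-\frac\beta2(t-2\pi n)^2}\quad(SD).
\]
In both cases $f$ is even, Lipschitz and strictly increasing on $[0,\pi]$, the Fourier coefficients of $w_\beta$ are nonnegative, and
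\begin{equation}\label{wf}
e^{-\beta f}\le w_\beta\le4e^{-\beta f}\qquad\text{for }\beta\ge1.
\end{equation}

\subsection{Gibbs states}
A probability measure on configurations is a \emph{Gibbs state} at inverse temperature $\beta$ if, for every finite $\Lambda\subset\Z^d$, the conditional law of $\theta|_\Lambda$ given the other spins has density proportional to $\prod_{b\cap\Lambda\ne\emptyset}w_\beta(\nabla_b\theta)$. We refer to \cite{Ge} for the general theory. A \emph{twist} is a real function $A$ on the bonds. The twisted model is obtained by replacing $\nabla_b\theta$ with $\nabla_b\theta-A_b$.

\section{The topological singularities}\label{sing}

\subsection{Discrete vortices}
We denote by $\omega_b\in(-\pi,\pi]$ the representative of $\nabla_b\theta$, or of $\nabla_b\theta-A_b$ in a twisted model. For a function $g$ on the transverse bonds we set
\[
\curl g(z):=g_{(z,z+e_1)}+g_{(z+e_1,z+e_1+e_2)}-g_{(z+e_2,z+e_1+e_2)}-g_{(z,z+e_2)}.
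\]
The \emph{vorticity} of a configuration of the untwisted model is
\[
q(z):=\tfrac1{2\pi}\curl\omega(z)\in\{-1,0,1\}.
\]
Up to conventions, this is the discrete vorticity, or dislocation function, of \cite{ACP}.

\subsection{Planar ground states}
A configuration is a \emph{ground state} if no change of finitely many spins lowers the energy $\sum_bf(\nabla_b\theta)$. A vortex can pass continuously from one plaquette to the next only if $\omega_b$ crosses $\pi$ on their common bond. The next lemma shows that this costs energy.

\begin{lemma}\label{planar}
If $\theta$ is a ground state on $\Z^2$ for the $XY$ or the $SD$ energy, then $\omega_b\ne\pi$ for every bond $b$.
\end{lemma}

\begin{proof}
Suppose that $\omega_{b_0}=\pi$. We may assume $b_0=(0,e_1)$.

In the $SD$ case, $f(a+t)+f(a-t)-2f(a)$ is at most $t^2$ for every $a$, and equals $t^2-2\pi|t|$ for $a=\pi$ and $|t|\le\pi$. If we change $\theta_0$ by $t$ or by $-t$, the sum of the two energy variations is at most $4t^2-2\pi|t|$. This is negative for small $t\ne0$.

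In the $XY$ case, minimality gives
\begin{equation}\label{hess}
\sum_b\cos\omega_b\,(\nabla_b\psi)^2\ge0
\end{equation}
for every finitely supported real $\psi$. Take $\psi=3$ at $e_1$ and $\psi=1$ at the three neighbors of $e_1$ other than $0$. Take $\psi=-3$ at $0$ and $\psi=-1$ at the three neighbors of $0$ other than $e_1$. Set $\psi=0$ elsewhere.

The bond $b_0$ contributes $-36$ to \eqref{hess}. Consider one of the two plaquettes containing $b_0$. On its three other bonds $|\nabla_b\psi|=2$, and the oriented increments $a_1,a_2,a_3$ of $\theta$ add up to $\pi$ modulo $2\pi$. Hence
\[
3-2(\cos a_1+\cos a_2+\cos a_3)=|1-e^{ia_1}-e^{-ia_2}|^2\ge0,
\]
and the two plaquettes contribute at most $12$. The two bonds which prolong $b_0$ contribute at most $8$. There remain $14$ bonds with $|\nabla_b\psi|=1$. The sum in \eqref{hess} is thus at most $-2$, a contradiction.
\end{proof}

\subsection{A torus with one flux quantum}\label{torus}
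Let $\Z_M:=\Z/M\Z$. On the torus $\Z_M^2\times\Z_N^k$ and on the slab $\Z_M^2\times\Z^k$ we use the following twist. For $0\le x_1,x_2<M$ we set
\[
A_{(z,z+e_2)}:=\frac{2\pi x_1}{M^2},\qquad A_{(z,z+e_1)}:=-\frac{2\pi x_2}{M}\quad\text{if }x_1=M-1,
\]
and $A_b:=0$ on all other bonds. Then $A$ does not depend on $y$, and $\curl A=2\pi M^{-2}$ modulo $2\pi$. The twisted vorticity
\[
q(z):=\tfrac1{2\pi}\curl\omega(z)+M^{-2}
\]
is therefore an integer, and every configuration satisfies
\begin{equation}\label{flux}
\sum_{x\in\Z_M^2}q(x,y)=1\qquad\text{for every }y.
\end{equation}

Two twists with the same curl on a rectangle differ by a gradient, modulo $2\pi$. Given $x_0\in\Z_M^2$, we can thus translate $x_0$ to the origin and add to $\theta$ a function of $x$ in such a way that, for $|x|_\infty\le M/3$, the twist becomes $2\pi x_1/M^2$ in the direction $e_2$ and zero in the other directions. This does not change $\omega$ or $q$. We call it the \emph{gauge centered at $x_0$}.

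\begin{remark}\label{limits}
Consider Gibbs states on twisted tori or slabs whose sides tend to infinity, at inverse temperatures converging to $\beta$, in gauges centered at arbitrary points. By compactness, a subsequence converges weakly to a measure on configurations on $\Z^d$. In each fixed finite set the conditional densities converge uniformly to those of the untwisted model, and the latter are continuous in the boundary condition. Hence the limit is a Gibbs state of the untwisted model. The same holds if the measures are modified in a way that multiplies the conditional densities in each fixed finite set by a factor tending uniformly to one.
\end{remark}

\section{The reflection argument}\label{refl}

We regard a whole transverse section as a single spin, indexed by $y$. All transverse interactions, including the twist, then become part of the single spin measure. The estimates of this section do not depend on that measure.

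\subsection{The domination inequality}
The following lemma is due to \cite{FSS,FILS}. We include its short proof.

\begin{lemma}\label{dom}
Let $\Gamma$ be $(\R/2\pi\Z)^n$ or $\R^n$, and let $\rho\ne0$ be a finite measure with compact support in $\Gamma$. Let $\kappa>0$ be a continuous, even, positive definite function on $\Gamma$, vanishing at infinity if $\Gamma=\R^n$. For $N\ge4$ even and a $\Gamma$-valued function $B$ on the bonds of $\Z_N^k$, set
\[
Z(B):=\int\prod_b\kappa(\nabla_bs-B_b)\prod_y\rho(ds_y).
\]
Then $Z(B)\le Z(0)$.
\end{lemma}

\begin{proof}
The function $Z$ has a maximum. Among the maximizers, choose $B$ with the least number $n(B)$ of nonzero entries, and suppose that $B_{b_0}\ne0$. Cut the torus into two halves along two hyperplanes, one of which bisects $b_0$. On each cut bond write $\kappa$ as the Fourier transform of a positive measure. The Cauchy-Schwarz inequality gives
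\[
Z(B)^2\le Z(B^+)Z(B^-),
\]
where $B^\pm$ agrees with $B$ on one half, is extended to the other half by reflection, and vanishes on the cut bonds. Thus $B^+$ and $B^-$ are both maximizers. Since $n(B^+)+n(B^-)\le2n(B)-2$, this contradicts the choice of $B$.
\end{proof}

\subsection{Some consequences of the domination inequality}

\begin{lemma}\label{steep}
Let $0<\delta<\pi$. There is $c_\delta>0$ such that, for $\beta\ge1$,
\begin{equation}\label{steepb}
\PP\big(|\omega_b|>\delta\text{ for every }b\in X\big)\le\big(8e^{-c_\delta\beta}\big)^{|X|}
\end{equation}
in each of the following cases.
\begin{itemize}
\item[a)] $\PP$ is the Gibbs measure on the twisted torus $\Z_M^2\times\Z_N^k$, with $N\ge4$ even, and $X$ is any set of longitudinal bonds.
\item[b)] $\PP$ is the untwisted Gibbs measure in a box with free boundary conditions, and $X$ is any set of bonds of the box.
\end{itemize}
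\end{lemma}

\begin{proof}
In both cases, for every real function $B$ on $X$,
\begin{equation}\label{ratio}
\EE\prod_{b\in X}\frac{w_\beta(\omega_b-B_b)}{w_\beta(\omega_b)}\le1.
\end{equation}
In case a) this is Lemma \ref{dom} with $\Gamma=(\R/2\pi\Z)^{M^2}$ and $\kappa(s)=\prod_xw_\beta(s_x)$, where $\rho$ carries the transverse weights. In case b), expand each weight in Fourier series and integrate. The twisted partition function is then a sum of nonnegative terms multiplied by phases, and the phases equal one when $B=0$.

Let $c_\delta$ be the minimum of $f(t)-f(t-\delta)$ on $[\delta,\pi]$. Fix signs $\sigma_b=\pm1$ and take $B_b=\sigma_b\delta$. On the event that $\sigma_b\omega_b>\delta$ for every $b\in X$, each factor in \eqref{ratio} is at least $\frac14e^{c_\delta\beta}$, by \eqref{wf}. Summing over the signs gives \eqref{steepb}.
\end{proof}

The second consequence is an infrared bound with no contribution from the zero mode.

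\begin{proposition}\label{pure}
Let $k\ge3$, $\beta>0$, and let $\rho\ne0$ be a finite measure with compact support in $\R^n$. The model on $\Z^k$ with single spin measure $\rho$ and bond weight $e^{-\frac\beta2|s-s'|^2}$ has a translation invariant Gibbs state in which every coordinate $s^i$ satisfies
\begin{equation}\label{var}
\operatorname{Var}\Big(\ell^{-k}\sum_{y\in[1,\ell]^k}s^i_y\Big)\le\frac{C}{\beta}\,\ell^{2-k}\qquad\text{for every integer }\ell\ge1.
\end{equation}
The constant $C$ depends only on $k$.
\end{proposition}

\begin{proof}
For $h\in\R^n$, consider the model on $\Z_N^k$ with $\rho$ replaced by $e^{h\cdot s}\rho$. Lemma \ref{dom} gives
\[
\EE\exp\Big(\beta\sum_bB_b\cdot\nabla_bs\Big)\le\exp\Big(\frac\beta2\sum_b|B_b|^2\Big).
\]
Let $G_N$ be the Green function of $-\Delta$ on the torus, with zero average, and let $g$ be a finitely supported real function. Take $B=t\nabla(G_N*g)$ in the coordinate $i$, and expand to second order in $t$. If $\bar s$ is the average of $s$ over the torus, we obtain
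\begin{equation}\label{ir}
\EE\Big(\sum_yg(y)(s^i_y-\bar s^i)\Big)^2\le\frac1\beta\sum_{y,y'}G_N(y-y')g(y)g(y').
\end{equation}
Since $k\ge3$, $G_N$ converges pointwise to the Green function $G$ of $\Z^k$.

The pressure is a convex function of $h$, so it is differentiable almost everywhere. At a point of differentiability, the exponential Chebyshev inequality shows that the bounded variable $\bar s$ converges in probability to a constant. By \eqref{ir}, every limit point as $N\to\infty$ is then a translation invariant Gibbs state with
\[
\operatorname{Var}\Big(\sum_yg(y)s^i_y\Big)\le\frac1\beta\sum_{y,y'}G(y-y')g(y)g(y').
\]
Let $h\to0$ through points of differentiability and take a further limit point. This is a translation invariant Gibbs state for $h=0$, and it satisfies the same inequality. Since $G(y)\le C(1+|y|)^{2-k}$, we obtain \eqref{var}.
\end{proof}

\section{Flat vortex sheets at low temperature}\label{low}

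\begin{theorem}\label{thmA}
Let $d\ge4$, and consider the $XY$ or the $SD$ model. There are $\beta_0,c,C>0$ such that, for every $\beta\ge\beta_0$, there is a Gibbs state $\mu$ which is invariant under longitudinal translations and has the following properties.
\begin{itemize}
\item[i)] $\mu\big(q(0,y)=1\big)\ge1-e^{-c\beta}$ for every $y\in\Z^{d-2}$.
\item[ii)] The set $V:=\{x\in\Z^2:\mu(q(x,0)\ne0)\ge\frac12\}$ has at most $CR$ points in $[-R,R]^2$, for every $R\ge1$.
\end{itemize}
In particular, $\mu$ is not translation invariant, and it has infinitely many distinct translates.
\end{theorem}

The last assertion follows from i) and ii), since $V$ is nonempty and has density zero. We prove the theorem in four steps. In the first three we work on the twisted torus $\T:=\Z_N^2\times\Z_N^k$, with $M=N$ even, and $\PP$ denotes its Gibbs measure.

\subsection{The bad sites are rare}
Let $L\ge2$ be an integer, to be fixed in Lemma \ref{local}. Set $\delta:=1/L$ and $Q_z:=z+[-L,L]^d$. We use the following terms.
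\begin{itemize}
\item A longitudinal bond is \emph{steep} if $|\omega_b|>\delta$.
\item A site $z$ is \emph{bad} if one of the bonds $b=(z,z+e_j)$ is steep, or is transverse and satisfies $|\omega_b|\ge\pi-3\delta$.
\item The box $Q_z$ is \emph{excited} if the energy $\sum_bf(\omega_b)$ can be lowered by more than $\delta$ by changing the spins in $Q_z$.
\end{itemize}

\begin{lemma}\label{local}
There is $L$ such that the following holds for all $N\ge10L$ and all configurations on $\T$. If $z$ is bad, then $Q_z$ is excited or contains a steep bond.
\end{lemma}

\begin{proof}
Otherwise, for every $L$ there are $N\ge10L$, a configuration and a bad site for which both alternatives fail. Translate that site to the origin, pass to the centered gauge, and let $L\to\infty$ along a subsequence. The twist tends to zero on every bond, and the configurations converge to some $\theta$ on $\Z^d$. This limit is a ground state, it does not depend on $y$, and it has $\omega_b=\pi$ on a transverse bond.

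Let $\psi$ be finitely supported in $\Z^2$, and let $E$ be the variation of the planar energy when $\psi$ is added to $\theta(\cdot,0)$. Adding $\psi(x)\mathbf 1_{[1,\ell]^k}(y)$ to $\theta$ changes the energy by $\ell^kE+O(\ell^{k-1})$. Hence $E\ge0$, and $\theta(\cdot,0)$ is a planar ground state. This contradicts Lemma \ref{planar}.
\end{proof}

From now on $L$ is fixed and $N\ge10L$.

\begin{lemma}\label{peierls}
There is $c>0$ such that, for $\beta$ large independently of $N$, and with $p:=e^{-c\beta}$,
\[
\PP(\text{every site of }X\text{ is bad})\le p^{|X|}\qquad\text{for every }X\subset\T.
\]
\end{lemma}

\begin{proof}
Fix the spins outside $Q_z$. Since $f$ is Lipschitz, the configurations in $Q_z$ whose energy is within $\delta/2$ of the minimum form a set of Lebesgue measure at least $c$. By \eqref{wf}, the conditional probability that $Q_z$ is excited is therefore at most $Ce^{-\beta\delta/2}$.

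Choose $X'\subset X$ with mutual $\ell^\infty$ distances at least $2L+3$ and $|X'|\ge(4L+5)^{-d}|X|$. Let $X''\subset X'$. By successive conditioning, all the boxes $Q_z$ with $z\in X''$ are excited with probability at most $(Ce^{-\beta\delta/2})^{|X''|}$. By Lemma \ref{steep} a), they all contain a steep bond with probability at most $(Ce^{-c_\delta\beta})^{|X''|}$.

If every site of $X$ is bad, Lemma \ref{local} shows that one of these two events occurs for some $X''$ with $|X''|\ge|X'|/2$. There are at most $2^{|X'|}$ choices of $X''$, and the lemma follows.
\end{proof}

\subsection{The torus contains a flat sheet}
A transverse section contains about $N^2$ thermal vortices, up to a small factor, so \eqref{flux} alone does not locate the sheet. We show that these vortices can be removed without changing the total vorticity.

Call \emph{cluster} a connected component of the set of bad sites, two sites being adjacent if their $\ell^\infty$ distance is one. For $x\in\Z_N^2$, define the column $\Pi_x:=(x+\{0,1\}^2)\times\Z_N^k$.

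\begin{lemma}\label{decomp}
Let $k\ge2$, and suppose that every cluster has at most $\sqrt N$ sites. Then there is $\bar q:\Z_N^2\to\Z$ with $\sum_x\bar q(x)=1$ such that, for every $x$,
\begin{equation}\label{holes}
\#\{y:q(x,y)\ne\bar q(x)\}\le\sum_{\K\cap\Pi_x\ne\emptyset}(2|\K|)^k,
\end{equation}
where the sum runs over clusters.
\end{lemma}

\begin{proof}
For a transverse bond $b=(z,z')$ and $j\ge3$, set
\[
n_j(b):=\tfrac1{2\pi}\big(\omega_{b+e_j}-\omega_b-\omega_{(z',z'+e_j)}+\omega_{(z,z+e_j)}\big).
\]
This is an integer, because the twist does not depend on $y$ and vanishes on longitudinal bonds. Since the curl of a gradient is zero,
\begin{equation}\label{grad}
q(z+e_j)-q(z)=\curl n_j(z).
\end{equation}
If neither $z$ nor $z'$ is bad, then $2\pi|n_j(b)|\le\pi+(\pi-3\delta)+2\delta<2\pi$, so $n_j(b)=0$. Hence $n_j=\sum_\K n_j^\K$, where $n_j^\K$ is the restriction of $n_j$ to the bonds with an endpoint in the cluster $\K$. Set $g_j^\K:=\curl n_j^\K$. Then
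\begin{equation}\label{neutral}
\sum_xg_j^\K(x,y)=0\qquad\text{for every }y,
\end{equation}
and $g_j^\K(x,y)=0$ unless $\K$ meets $(x+\{0,1\}^2)\times\{y\}$.

For $j,l\ge3$, consider
\[
g_j^\K(z)+g_l^\K(z+e_j)-g_j^\K(z+e_l)-g_l^\K(z).
\]
By \eqref{grad}, the sum of these expressions over all clusters is zero. Each of them vanishes unless $\K$ meets $z+\{0,1\}^d$, and at most one cluster does so. Thus each of them is zero. In other words, for every $\K$ and $x$, $g^\K(x,\cdot)$ is a closed one-form on $\Z_N^k$.

This form is supported on the bonds of a cube $Y_\K\subset\Z_N^k$ with $(|\K|+1)^k$ sites, which does not depend on $x$. Since $k\ge2$, in every coordinate direction there is a straight loop avoiding $Y_\K$, and the complement of $Y_\K$ is connected. Therefore $g^\K(x,\cdot)$ is the gradient of an integer valued function $q^\K(x,\cdot)$ which vanishes outside $Y_\K$. This function is identically zero if $\K$ does not meet $\Pi_x$. By \eqref{neutral}, $\sum_xq^\K(x,y)$ is constant in $y$, and so it is zero.

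By \eqref{grad}, the function $\bar q:=q-\sum_\K q^\K$ does not depend on $y$. By \eqref{flux}, it has sum one. The bound \eqref{holes} follows from $|Y_\K|\le(2|\K|)^k$.
\end{proof}

Set $U_x:=\#\{y:q(x,y)\ge1\}$.

\begin{proposition}\label{sheet}
Let $d\ge4$ and let $\beta$ be large. With probability tending to one as $N\to\infty$, there is $x\in\Z_N^2$ such that $U_x\ge(1-Cp)N^k$.
\end{proposition}

\begin{proof}
At most $C^n$ connected sets of $n$ sites contain a given site. By Lemma \ref{peierls}, the probability that some cluster has more than $\sqrt N$ sites is thus at most $N^d(Cp)^{\sqrt N}$, which tends to zero.

Let $\varphi(\K):=(2|\K|)^k$ and $t:=(2\sqrt N)^{-k}$. Let $\mathcal F_x$ be the family of all connected sets which meet $\Pi_x$ and have at most $\sqrt N$ sites. Let $S_x$ be the sum of $\varphi$ over the clusters that belong to $\mathcal F_x$. On $\mathcal F_x$ we have $e^{t\varphi}\le1+2t\varphi$. Expand the product of these bounds over the clusters, and apply Lemma \ref{peierls} to unions of disjoint sets. This gives
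\[
\EE e^{tS_x}\le\prod_{\K\in\mathcal F_x}\big(1+2t\varphi(\K)p^{|\K|}\big)\le\exp\Big(8tN^k\sum_{n\ge1}(2n)^k(Cp)^n\Big)\le e^{C_1tpN^k}.
\]
Hence $\PP(S_x\ge2C_1pN^k)\le\exp(-C_12^{-k}pN^{k/2})$. This still tends to zero after summation over the $N^2$ values of $x$.

With probability tending to one, Lemma \ref{decomp} therefore applies, and the right hand side of \eqref{holes} is at most $2C_1pN^k$ for every $x$. Since $\sum_x\bar q(x)=1$, some $x$ has $\bar q(x)\ge1$.
\end{proof}

\subsection{Proof of i)}
By Proposition \ref{sheet}, for $N$ large there is a deterministic point $x_N$ such that $U:=U_{x_N}$ satisfies
\[
\PP\big(U\ge(1-Cp)N^k\big)\ge\frac1{2N^2}.
\]
Let $\widetilde\PP$ be the probability measure proportional to $e^{U/N}\PP$. By Jensen's inequality,
\[
\frac1N\,\widetilde\EE U\ge\log\EE e^{U/N}\ge(1-Cp)N^{k-1}-\log(2N^2).
\]
The measure $\widetilde\PP$ is invariant under longitudinal translations. Thus, for every $y$,
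\begin{equation}\label{tilt}
\widetilde\PP\big(q(x_N,y)\ge1\big)\ge1-Cp-N^{1-k}\log(2N^2),
\end{equation}
and the last term tends to zero because $k\ge2$.

Let $\mu$ be a limit point of $\widetilde\PP$ in the gauge centered at $x_N$. The factor $e^{U/N}$ multiplies the conditional densities in a fixed finite set by $1+O(1/N)$. By Remark \ref{limits}, $\mu$ is a Gibbs state. It is invariant under longitudinal translations.

On the plaquette at $(0,y)$, the twisted and untwisted vorticities agree unless one of the four increments of $\theta$ is within $CN^{-2}$ of $\pi$. Moreover, the untwisted vorticity is continuous $\mu$-almost everywhere, since the finite marginals of $\mu$ have densities. We can therefore pass to the limit in \eqref{tilt}, and obtain $\mu(q(0,y)=1)\ge1-Cp$. This is i), after decreasing $c$. \qed

\subsection{Proof of ii)}
Let $R\ge1$ be an integer and $\Lambda:=[-R,R+1]^2\times[1,R]^k$. Given the spins outside $\Lambda$, the conditional law of $\mu$ has density at most $e^{C\beta R^{d-1}}$ with respect to the measure in $\Lambda$ with free boundary conditions.

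Consider the $n$ plaquettes based at the points of $(V\cap[-R,R]^2)\times[1,R]^k$. Under $\mu$, the expected number of them with $q\ne0$ is at least $n/2$. With probability at least $1/3$, this number is therefore at least $n/4$. A plaquette with $q\ne0$ has a bond with $|\omega_b|\ge\pi/2$, and each transverse bond belongs to two transverse plaquettes. On this event, at least $n/8$ among at most $4n$ given bonds thus satisfy $|\omega_b|>\pi/4$. Lemma \ref{steep} b) gives
\[
\tfrac13\le e^{C\beta R^{d-1}}\,2^{4n}\big(8e^{-c\beta}\big)^{n/8}.
\]
For $\beta$ large this implies $n\le CR^{d-1}$. Since $n=|V\cap[-R,R]^2|\,R^{d-2}$, we obtain ii). \qed

\begin{remark}
The states of Theorem \ref{thmA} continue the planar vortices to positive temperature. Indeed, the factor $e^{U/N}$ can be included in $\rho$, so \eqref{steepb} holds for longitudinal bonds under $\widetilde\PP$ and $\mu$, for every $\delta$. The bound on excited boxes holds in every Gibbs state, for every $L$. Hence every limit point of $\mu$ as $\beta\to\infty$ is concentrated on ground states which do not depend on $y$. By Lemma \ref{planar}, $q$ is continuous at these configurations, so they are planar ground states with $q(0)=1$.
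\end{remark}

\section{Vortex states up to the critical temperature}\label{all}

In this section we consider the $XY$ model. Close to the critical point the vorticity of a single plaquette is dominated by thermal noise, so we detect the defect through the magnetization.

\subsection{The homogeneous phase}
Given a probability measure $\lambda$ and a finitely supported $a:\Z^d\to\Z$, we write $\hat\lambda(a):=\lambda(e^{ia\cdot\theta})$. Let $\mu^+_{r,\beta}$ be the Gibbs measure in $\Lambda_r:=[-r,r]^d$ with $\theta=0$ outside. We use three known facts.
\begin{itemize}
\item[(F1)] By Ginibre's inequalities \cite{G}, $\hat\mu^+_{r,\beta}(a)$ is real and nonnegative. It is nondecreasing in the coupling constant of each bond, and nonincreasing in $r$. The limit $\mu_\beta^+$ as $r\to\infty$ is a Gibbs state, invariant under all symmetries of the lattice.
\item[(F2)] For $d\ge3$, $\beta_c:=\inf\{\beta:\mu^+_\beta(\cos\theta_0)>0\}$ is finite \cite{FSS}.
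\item[(F3)] Let $P(\beta)$ be the pressure associated with the weight $e^{\beta\cos t}$. It is convex, and every translation invariant Gibbs state $\lambda$ at inverse temperature $\beta$ satisfies
\[
P'_-(\beta)\le\sum_{j=1}^d\lambda\big(\cos(\theta_{e_j}-\theta_0)\big)\le P'_+(\beta);
\]
see \cite[Chapter 16]{Ge}.
\end{itemize}

Fix $\beta>\beta_c$. By (F1) we can define
\[
\nu:=\lim_{\beta'\uparrow\beta}\mu^+_{\beta'},\qquad m_*:=\nu(v(0))>0.
\]
Taking the limit from below will allow us to include the values of $\beta$, if there are any, at which $P$ is not differentiable. By (F3), applied at $\beta'<\beta$,
\begin{equation}\label{left}
\sum_{j=1}^d\nu\big(\cos(\theta_{e_j}-\theta_0)\big)\le P'_-(\beta).
\end{equation}
Moreover, $\hat\nu(\delta_z-\delta_{z'})>0$ for all $z,z'$. This follows from (F1), by keeping only the couplings along a path from $z$ to $z'$.

The next lemma is a form of the inequalities of Messager, Miracle-Sole and Pfister \cite{MMP}.

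\begin{lemma}\label{mmp}
Let $\lambda$ be a mixture of Gibbs measures in $\Lambda_r$ at inverse temperature $\beta'$, with arbitrary twists and boundary conditions. Set $\Phi:=\hat\mu^+_{r,\beta'}$. Then, for $a,a'$ supported in $\Lambda_r$,
\begin{gather}
|\hat\lambda(a)|\le\Phi(a),\label{m1}\\
\big|\Phi(a'+a)\hat\lambda(a')-\Phi(a')\hat\lambda(a'+a)\big|^2\le2\big(\Phi(a)-\operatorname{Re}\hat\lambda(a)\big).\label{m2}
\end{gather}
\end{lemma}

\begin{proof}
Both inequalities are convex in $\lambda$, and a boundary condition can be absorbed in the twist. We may thus assume that $\lambda$ has a twist $A$ and zero boundary condition.

Let $\theta$ and $\theta'$ be independent, with laws $\mu^+_{r,\beta'}$ and $\lambda$. Write $\theta=s-t$ and $\theta'=s+t$, with $s=t=0$ outside $\Lambda_r$. The map $(s,t)\mapsto(\theta,\theta')$ is a surjective homomorphism of tori, so it preserves the Haar measure. We can therefore take $(s,t)$ with density proportional to
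\[
\exp\Big(2\beta'\sum_b\cos\big(\nabla_bs-\tfrac12A_b\big)\cos\big(\nabla_bt-\tfrac12A_b\big)\Big).
\]
Expanding the exponential shows that $\langle F,F'\rangle:=\EE[F(s)\overline{F'(t)}]$ is a nonnegative Hermitian form. For $F_a(s):=e^{ia\cdot s}$ and $a\equiv\tilde a$ modulo $2$,
\[
\langle F_a,F_{\tilde a}\rangle=\Phi\Big(\frac{a+\tilde a}2\Big)\hat\lambda\Big(\frac{a-\tilde a}2\Big).
\]
The Cauchy-Schwarz inequality for $F_a$ and $F_{-a}$ is \eqref{m1}. The same inequality for $F_{2a'+a}$ and $F_a-F_{-a}$ gives \eqref{m2}, since $\Phi\le1$.
\end{proof}

\subsection{The vortex states}
For a state $\mu$ which is invariant under longitudinal translations, we set
\[
m(x):=\mu(v(x,0))\in\mathbb C,\qquad v_\ell(x):=\ell^{-k}\sum_{y\in[1,\ell]^k}v(x,y).
\]
We denote by $[\,\cdot\,]_R$ the average over $x\in\Z^2\cap[-R,R]^2$.

\begin{theorem}\label{thmB}
Let $d\ge5$ and $\beta>\beta_c$. The $XY$ model has a Gibbs state $\mu$ which is invariant under longitudinal translations and has the following properties.
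\begin{itemize}
\item[i)] $0$ belongs to the convex hull of the four values $m(x)$, $x\in\{0,1\}^2$.
\item[ii)] $\mu\big(|v_\ell(x)-m(x)|^2\big)\le C\beta^{-1}\ell^{4-d}$ for every $x$ and $\ell$.
\item[iii)] $|m|\le m_*$ everywhere, and
\[
\lim_{R\to\infty}\big[\,m_*^2-|m|^2+|\nabla m|^2\,\big]_R=0.
\]
\end{itemize}
In particular, $m$ is neither constant nor periodic, and $\mu$ is not translation invariant.
\end{theorem}

Indeed, by iii) a periodic $m$ would be a nonzero constant, which contradicts i). For $\beta<\beta_c$, on the other hand, \eqref{m1} shows that every Gibbs state has zero magnetization at every site.

\begin{proof}
\emph{Step 1: construction of $\mu$.}
By a diagonal argument, choose $\beta_n\uparrow\beta$ and $r_n\to\infty$ such that $\mu^+_{r_n,\beta_n}\to\nu$. Set $M_n:=10r_n$. Since $1-\cos\nabla_b\theta=\frac12|\nabla_bv|^2$, we can apply Proposition \ref{pure} to the twisted slab $\Z_{M_n}^2\times\Z^k$. Here $s_y:=v(\cdot,y)\in\R^{2M_n^2}$, and $\rho$ carries the transverse weights. We obtain a Gibbs state $\mu_n$ on the slab, at inverse temperature $\beta_n$, which is invariant under longitudinal translations. Its magnetization $m_n$ satisfies
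\begin{equation}\label{varn}
\mu_n\big(|v_\ell(x)-m_n(x)|^2\big)\le C\beta_n^{-1}\ell^{2-k}.
\end{equation}

If $m_n$ vanishes at some point, call that point $x_n$. Otherwise apply \eqref{flux} to the configuration $\arg m_n$, and let $x_n$ be a point where its twisted vorticity is at least one. Let $\mu$ be a limit point of $\mu_n$ in the gauge centered at $x_n$. It is a Gibbs state at inverse temperature $\beta$, by Remark \ref{limits}. The bound \eqref{varn} is gauge invariant and passes to the limit, which gives ii).

\emph{Step 2: proof of} i).
If i) fails, the four values of $m$ lie in an open half plane whose boundary contains $0$. For large $n$ the four values of $m_n$ are then nonzero, and their arguments lie in a fixed interval of length less than $\pi$. The twist tends to zero. Hence the configuration $\arg m_n$, with the arguments taken in that interval, has $\omega_b=\nabla_b\arg m_n-A_b$ on the four bonds of the plaquette. Its twisted vorticity there is zero, contrary to the choice of $x_n$.

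\emph{Step 3: the averages of $\mu$ have the two-point function of $\nu$.}
The restriction of $\mu_n$ to $\Lambda_{r_n}$ satisfies the hypothesis of Lemma \ref{mmp}. In the limit, $\lambda=\mu$ satisfies \eqref{m1} and \eqref{m2} with $\Phi=\hat\nu$. In particular, $|m|\le m_*$.

Take any sequence of radii $R\to\infty$. Along a subsequence, the averages of the translates of $\mu$ by $x\in[-R,R]^2$ converge to a translation invariant Gibbs state $\lambda$. By convexity and the invariance of $\nu$, this state also satisfies \eqref{m1} and \eqref{m2} with $\Phi=\hat\nu$. By \eqref{m1},
\[
\lambda(\cos\nabla_b\theta)\le\nu(\cos\nabla_b\theta)\qquad\text{for every bond }b.
\]
By (F3) and \eqref{left}, the sum over the $d$ directions satisfies the opposite inequality. Equality therefore holds on every bond.

Apply \eqref{m2} with $a'=\delta_0-\delta_z$ and $a=\delta_z-\delta_{z'}$, where $z'$ is a neighbor of $z$. Its right hand side vanishes. Since $\hat\nu$ is positive on differences of Dirac masses, the ratio
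\[
\hat\lambda(\delta_0-\delta_z)\big/\hat\nu(\delta_0-\delta_z)
\]
takes the same value at $z$ and $z'$. It equals one at $z=0$. Hence
\begin{equation}\label{two}
\lambda\big(v(z)\overline{v(z')}\big)=\nu\big(v(z)\overline{v(z')}\big)\qquad\text{for all }z,z'.
\end{equation}

\emph{Step 4: proof of} iii).
Set $\eta_\ell:=C\beta^{-1}\ell^{2-k}$, with the constant of ii). Along the subsequence of Step 3, Jensen's inequality, \eqref{two} and ii) give
\[
m_*^2\le\nu\big(|v_\ell(0)|^2\big)=\lim_R\big[\mu(|v_\ell|^2)\big]_R\le\liminf_R\,[\,|m|^2\,]_R+\eta_\ell\le m_*^2+\eta_\ell.
\]
Letting $\ell\to\infty$, we obtain $[\,|m|^2\,]_R\to m_*^2$. The same chain of inequalities shows that $\nu(|v_\ell(x)-m_*|^2)\le\eta_\ell$. Using Jensen's inequality and \eqref{two} once more, for $i=1,2$ we get
\[
\limsup_R\big[\,|m(\cdot+e_i)-m|^2\,\big]_R\le\nu\big(|v_\ell(e_i)-v_\ell(0)|^2\big)\le4\eta_\ell.
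\]
Again let $\ell\to\infty$. Since the initial sequence of radii was arbitrary, iii) follows.
\end{proof}

\section{Further extensions and conclusions}\label{further}

\subsection{Other symmetry groups}
Proposition \ref{pure} does not depend on the space of spins, so it applies to defects of any codimension. The $O(n)$ model has spins $v(z)$ in the unit sphere of $\R^n$ and bond weight $e^{-\frac\beta2|v-v'|^2}$. The cases $n=1$ and $n=3$ are the Ising and Heisenberg models.

\begin{theorem}\label{thmC}
Let $n\ge1$ and $d\ge n+3$. For $\beta$ large, the $O(n)$ model on $\Z^d$ has a Gibbs state which is not translation invariant. For $n=1$ this holds at every temperature below the critical one.
\end{theorem}

For $n=1$, the classical results \cite{D,vB} reach the critical temperature of the model in dimension $d-1$.

\begin{proof}
Write $\Z^d=\Z^n\times\Z^k$, where now $k=d-n\ge3$. Let $R_i$ be the reflection of the $i$-th coordinate of $\R^n$. On the slab of side $M$, impose $v(x+Me_i,y)=R_iv(x,y)$ for $i=1,\dots,n$, and take the state given by Proposition \ref{pure}.

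The multilinear interpolation of its magnetization is a continuous section of a vector bundle of rank $n$ over the $n$-torus. This bundle has the section $x\mapsto(\sin(\pi x_i/M))_{i=1}^n$, which has exactly one zero, and that zero is nondegenerate. Its Euler number modulo $2$ is therefore one, and every continuous section vanishes somewhere. Hence $0$ lies in the convex hull of the magnetizations at the vertices of some unit cube.

Translate this cube to the origin and let $M\to\infty$ along a subsequence. We obtain a Gibbs state $\mu$ on $\Z^d$ with the same property, which also satisfies \eqref{var}. If $\mu$ were translation invariant, its magnetization would be zero, and so
\begin{equation}\label{last}
\mu\big(|v_\ell(0)|^2\big)\le nC\beta^{-1}\ell^{2-k}\qquad\text{for every }\ell.
\end{equation}
For $\ell=1$ the left hand side equals one, so \eqref{last} is impossible when $\beta>nC$.

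Let now $n=1$. By Bodineau's theorem \cite{Bo}, below the critical temperature every translation invariant Gibbs state is a convex combination of the plus and minus states. By Jensen's inequality, the left hand side of \eqref{last} is then at least the square of the spontaneous magnetization. This is a contradiction for large $\ell$.
\end{proof}

\subsection{Low dimensions}
Lemmas \ref{local} and \ref{peierls} also hold for $d=3$. The argument then stops at Lemma \ref{decomp}, because a single kink disconnects a line and can displace half of it. We expect that vortex lines are rough for $d=3$, and that there are no vortex states for $d\le3$. We have no proof of this. For $d=4$, we do not know whether the sheet becomes rough before the critical temperature is reached.

\subsection{The structure of the states}
Theorems \ref{thmA} and \ref{thmB} show that the defects occupy a set of density zero. They do not show that there is only one defect, or that the winding number at infinity is $\pm1$. We expect that $m(x)$ is asymptotic to $m_*(x_1\pm ix_2)/|x|$, up to a rotation. We also expect that the same states arise from the boundary condition $v=(x_1+ix_2)/|x|$, suitably centered. Both statements seem to require a sharp estimate of the free energy of the sheet, in terms of the Ginzburg-Landau energy with a temperature dependent stiffness. Such an estimate would extend the equivalence proved in \cite{ACP} to positive temperature.

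\end{document}
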